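# Persistently foliar knots from real roots of the Alexander polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a Seifert matrix of a minimal genus Seifert surface for a knot $\kappa$ in $S^3$, and suppose that $\det(V-tV^T)$ vanishes for some real $t\ge 0$. We show that every nontrivial Dehn surgery on $\kappa$, other than a cabling surgery, contains a co-oriented taut foliation, and that $\kappa$ is persistently foliar if it is hyperbolic. This proves the L-space knot conjecture of Delman and Roberts for every hyperbolic knot whose Alexander polynomial has a positive real root or has breadth less than twice the genus. In particular, it holds for hyperbolic knots with trivial Alexander polynomial or with bi-orderable group.

The proof starts with a lamination of the zero surgery that is transverse to the dual knot. We deform it, guided by an action of the fundamental group on the line, until the dual knot lies in a complementary region.

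## 1 Introduction

The L-space conjecture [BGW, Ju] predicts that an irreducible rational homology sphere contains a co-oriented taut foliation exactly when it is not an L-space. Delman and Roberts gave a sharper prediction for surgeries on a knot $\kappa\subset S^3$. A foliation of the knot exterior *strongly realizes* a slope if it meets the boundary transversely in curves of that slope. The knot is *persistently foliar* if every slope other than the meridian, rational or not, is strongly realized by a co-oriented taut foliation.

**Conjecture 1.1** (L-space knot conjecture [DR1]). *The persistently foliar knots are exactly those with no nontrivial L-space surgery and no reducible surgery.*

Let $g$ be the genus of $\kappa$, let $V$ be a Seifert matrix of size $2g$, and set
$$P_\kappa(t)=\det(V-tV^T).$$
The nonzero roots of $P_\kappa$ are those of the Alexander polynomial $\Delta_\kappa$. Zero is a root exactly when $\Delta_\kappa$ has breadth less than $2g$. For an L-space knot, $P_\kappa$ has no root in $[0,\infty)$, because such a knot is fibered [Gh, Ni1] and the nonzero coefficients of $\Delta_\kappa$ are alternately $1$ and $-1$ [OS]. In this paper we show that a root in $[0,\infty)$ produces the foliations that the conjecture predicts.

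**Theorem 7.1.** *Suppose that $P_\kappa$ has a root in $[0,\infty)$.*

1. *If $\kappa$ has no companion of nonzero winding number, and in particular if $\kappa$ is hyperbolic, then $\kappa$ is persistently foliar.*
2. *For every $\alpha\in\mathbb Q$, the $\alpha$-surgery on $\kappa$ contains a co-oriented taut foliation, unless $\kappa$ is a cable and $\alpha$ is its cabling slope.*

**Corollary 7.2.** *A hyperbolic knot is persistently foliar if its Alexander polynomial is trivial, if the leading coefficient of its Conway polynomial is negative, or if its group is bi-orderable. So is every composite knot with such a summand.*

**Corollary 7.3.** *If $P_\kappa$ has a root in $[0,\infty)$, then $\kappa$ satisfies the cabling conjecture, and a nontrivial surgery on $\kappa$ contains a co-oriented taut foliation if and only if it is irreducible.*

We compare these statements with earlier work. For an arbitrary nontrivial knot, Li and Roberts [LR] realize the slopes in some interval about $0$. Results about all slopes have required a concrete description of the knot:

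- a fibration with suitable monodromy [Ro];
- a connected sum or plumbing of a special kind [DR1, DR2];
- a suitable diagram [Sa], or a $(1,1)$-diagram [Ly];
- a suitable ideal triangulation, found by computer [Du].

Nie's recent theorem on slopes below $2g-1$ likewise starts from a positive braid [Nie]. Roots of $\Delta_\kappa$ have been used before to prove left-orderability of surgeries, but only for slopes near $0$. See [CD, HZ] for simple roots on the unit circle, and Gao [Gao] for simple positive roots. Clay and Rolfsen [CR] showed that a knot with bi-orderable group is not an L-space knot.

We proceed as follows. Let $Y$ be the zero surgery and $\beta\subset Y$ the dual knot. In Section 3 we describe laminations of $Y$ by equivariant functions on the universal cover, called *level systems*. We work with those whose complementary regions are taut and of least weight. In Sections 4 and 5 we prove that these form a compact family. In Section 6 we show that, for suitable actions on $\mathbb R$, such a function can be lowered as long as it is not constant along $\beta$. In Section 7 we construct the action from a root of $P_\kappa$. Lowering as far as possible puts $\beta$ inside a taut complementary region, and that region provides the persistence.

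The method does not settle Conjecture 1.1. It says nothing when $P_\kappa$ has no root in $[0,\infty)$, and so it leaves open the following case.

**Question 1.2.** Is a hyperbolic knot persistently foliar whenever $\det V>1$?

## 2 Acknowledgements

The argument borrows several ideas. Foliating a complementary region that contains the knot is Gabai's method [G2], and it is also the source of persistence in [DR1]. Minimizing Euler characteristic first and weight second is due to Tollefson and Wang [TW], building on Jaco, Floyd and Oertel [JO, FO]. The count in Lemma 5.2 is Kneser's. Lemma 6.1 adds weights to the construction of decomposing surfaces in [G1, Sc1]. Branched surfaces are built from orders in [Du, Li], and transversely affine laminations are studied in [Oe]. The affine action of Section 7.1 is that of Burde and de Rham [Bu, dR]. The order in Section 7.2 comes from the Burns–Hale argument [BH], in the forms found in [Na, ADS].

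## 3 Preliminary definitions

### 3.1 Cost and lw-taut blocks

Let $\kappa$ be a nontrivial knot, $X$ its exterior, $Y$ its zero surgery, and $\beta\subset Y$ the oriented core of the surgery. Fix a triangulation of $Y$ whose 1-skeleton $\Gamma$ contains $\beta$, a vertex $v\in\beta$, and a lift of $v$ to the universal cover, also written $v$. Let $G=\pi_1(Y,v)$, let $\mu\in G$ be the class of $\beta$, and let $\phi:G\to\mathbb Z$ be the abelianization, with $\phi(\mu)=1$.

We adopt two conventions.

- Surfaces are co-oriented and transverse to $\Gamma$, and they cross $\beta$ only positively. Thus a closed surface is null-homologous in $Y$ exactly when it misses $\beta$.
- Spheres and disks, other than normal disks, are understood to miss $\beta$. The words *incompressible*, *irreducible* and *essential* refer to the complement of $\beta$. In this sense $Y$ is irreducible.

For a compact surface $S$, set
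$$e(S)=-\chi(S\setminus\beta),\qquad w(S)=|S\cap\Gamma|,\qquad c(S)=(e(S),w(S)).$$
We call $w(S)$ the *weight* and $c(S)$ the *cost*. Costs are ordered lexicographically. No 2-sphere meets $\beta$ exactly once, so a closed surface without sphere components has $e\ge0$.

Let $N\subset Y$ be a compact sutured manifold [G1], with $\partial N=R_-\cup\gamma\cup R_+$ and $\gamma$ a union of annuli missing $\Gamma$. We allow $N=Y$. A *spanning surface* is a surface without sphere components, bounded by the cores of $\gamma$, which divides $N$ into a lower part containing $R_-$ and an upper part containing $R_+$, and is co-oriented upward.

**Definition 3.1.** $N$ is *lw-taut* if it is irreducible, $R_\pm$ have no sphere components, and $c(R_-)=c(R_+)\le c(S)$ for every spanning surface $S$.

Our surfaces $R_\pm$ will always lie in normal surfaces, so their closed components have positive weight. If $N$ is lw-taut, then compressing $R_\pm$ and discarding spheres would lower the cost. Hence $R_\pm$ are incompressible. Exchanging disks then gives the following.

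$(*)$ *If $N$ is lw-taut and $D\subset N$ is a properly embedded disk with $\partial D\subset R_\pm$, then $\partial D$ bounds a disk in $R_\pm$ of weight at most $w(D)$.*

### 3.2 Level systems

All actions on $\mathbb R$ are by increasing homeomorphisms.

**Definition 3.2.** A *level system* on $Y$, for a given action of $G$, is a continuous equivariant function $u:\widetilde Y\to\mathbb R$ that is nondecreasing along the lifts of $\beta$ and has the following form on each tetrahedron. It factors through a map, with connected fibers, onto a finite tree. The preimage of each open edge of the tree is a family of parallel normal disks, and $u$ is strictly monotone along that edge.

Let $\Sigma_t^\pm$ be the normal surface that agrees, in each tetrahedron, with $u^{-1}(t\pm\varepsilon)$ for small $\varepsilon>0$. It is co-oriented by $u$. When drawn disjointly, $\Sigma_t^-$ and $\Sigma_t^+$ cobound a thickened copy of $u^{-1}(t)$. A component of this region is said to have *height* $t$, and its quotient by its stabilizer is a *plateau*. A plateau may be noncompact. Its boundary is $R_-\cup R_+$, and the components of $R_\pm$ are *leaves*.

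The open simplices cut the plateaus into *pieces*. A piece lying between two parallel disks, arcs or points is a *slab* if their co-orientations agree and a *fold* if they disagree. The remaining pieces are *exceptional*. Each tetrahedron contains at most six exceptional three-dimensional pieces, counting all heights. There are no folds on $\beta$.

Only finitely many pieces in $Y$ are not slabs, and their union is open in the plateaus. The components of this union, shrunk slightly so as to be compact, are the *cores*. The rest of a plateau is a product $E\times I$ that $\Gamma$ meets in vertical arcs. The components of $E$ are *windows*.

A *block* is a compact sutured submanifold of a plateau, made of some of its cores and the product over a subsurface of its windows. A block is *cellular* if it is obtained by shrinking an open union of pieces. Every block lies in a cellular one.

Collapse each maximal family of parallel, coherently co-oriented disks, arcs or points to a single one. As in [FO], this gives a co-oriented branched surface $B(u)\subset Y$ that carries the leaves and whose complementary regions are the cores. Every closed surface carried by $B(u)$ is normal. Splitting $B(u)$ along windows exhibits any finite family of disjoint blocks as complementary regions.

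Conversely, assign real numbers to the lifted cores of $B(u)$, equivariantly for some action, so that they increase across each disk. Extending over the skeleta gives a level system with these heights and the same branched surface.

We also use level systems on a connected cellular block $N$, for actions of $\pi_1N$. The definition is the same, with pieces of $N$ in place of simplices, except for the boundary conditions. The function takes values in $[-\infty,\infty]$, equals $\pm\infty$ exactly on $R_\pm$, and is monotone across the sutures. So the tree of a piece has one infinite ray for each disk bounding it. The *constant* level system has a single vertex in each tree, at one common height.

Let $u'$ be a level system on a block $N$ of $u$. Replacing the tree point of each piece of $N$ by its tree for $u'$ gives a branched surface in $Y$. We say that it is obtained by *inserting* $u'$. Its complementary regions are the cores of $u'$ and the cores of $u$ outside $N$.

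**Definition 3.3.** A level system on $N$ is *lw-taut* if all of its blocks are. A window is *short* if it is compact and misses both $\beta$ and the sutures of $N$. Otherwise it is *long*. A *capped core* is a component of the union of the cores and the products over the short windows.

Capped cores are cellular blocks.

### 3.3 Gabai's foliations

We use the following consequences of Gabai's constructions. Call a co-oriented foliation of a sutured manifold *adapted* if it is tangent to $R_\pm$, transverse to $\gamma$, a suspension on each annular suture, and if each interior leaf is noncompact or meets an annular suture.

**Theorem 3.4** (Gabai). *Let $(N,\gamma)$ be a connected taut sutured manifold with $R_\pm\neq\emptyset$ that contains no closed nonseparating surface.*

1. *If $\gamma$ consists of annuli, then $N$ has an adapted foliation.*
2. *Suppose $\gamma$ has exactly one torus component $T$. There is a sequence of taut decompositions, along surfaces disjoint from $T$, ending in product pieces and one further piece $H$. This piece is a rational homology cobordism from $T$ to a torus $T'$ carrying a nonempty family of essential sutures. An adapted foliation of $H$ gives one of $N$ with the same restriction to $T$. An adapted foliation of a Dehn filling of $H$ along $T$ gives one of the corresponding filling of $N$.*

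The hierarchy for (1) is [G1, Theorem 4.2]. That for (2) is in the proof of [G2, Theorem 1.8], where atoroidality is used only afterwards, to identify $H$; see also [Ni2, §2]. The foliations come from the proof of [G1, Theorem 5.1]. The condition on leaves holds because the decomposing surfaces have boundary: at each stage, a leaf that meets a suture either continues to a suture or spirals.

Our foliations are topological. Their leaves can be made smooth by [Ca]. A foliation without compact leaves is taut.

## 4 Lw-tautness is a local property

Throughout this section, $u$ is a level system on $N$, which is $Y$ or a connected cellular block.

### 4.1 It is enough to check the capped cores

**Lemma 4.1.** *A block contained in an lw-taut block is lw-taut. If every capped core of $u$ is lw-taut, then $u$ is lw-taut.*

*Proof.* Let $N_1\subset N_2$ be blocks, with $N_2$ lw-taut. Then $N_1$ is irreducible, since it is cut from $N_2$ along properly embedded annuli. Extend a spanning surface $S$ of $N_1$ by the part of $R_-(N_2)$ outside $N_1$. No sphere is created: such a sphere would be crossed once by a vertical arc in a suture of $N_1$, and so could not bound a ball. Therefore $c(S)\ge c(R_-(N_1))$. Similarly $c(S)\ge c(R_+(N_1))$. Taking $S=R_\pm(N_1)$ proves the first statement.

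For the second, it now suffices to treat a block made of capped cores and a product $E\times I$, where each component of $E$ meets $\beta$ or has a boundary circle not attached to a core.

If a suture of an lw-taut capped core is inessential, that capped core is a product ball. Adjoin all such balls to $E\times I$ to form a product sutured manifold $\Pi$. We claim that $\Pi$ is lw-taut. It is taut, so $R_\pm$ minimize $e$. Let $S$ be an incompressible spanning surface of least cost. Sutures have weight zero, so disk exchanges remove all circles of intersection that are trivial on the sutures of the balls. For each ball, $S$ still meets its suture, in a circle that bounds a disk in $S$. An innermost such disk lies inside the ball, because the suture is essential outside it. Thus $S$ contains a spanning disk of each ball. It also crosses every vertical arc of $\Gamma$ outside the balls. Hence $w(S)\ge w(R_\pm(\Pi))$, as claimed.

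The whole block is obtained by gluing $\Pi$ to the remaining capped cores along annuli that are essential on both sides. It is therefore irreducible. Take an incompressible spanning surface of least cost, and arrange as before that it meets these annuli in essential circles. Cut it along the annuli and, on each side, cap all but one of the circles in adjacent pairs. This changes neither $e$ nor $w$. It creates no spheres, since no circle bounds a disk. The results are spanning surfaces of $\Pi$ and of the capped cores, and adding their cost inequalities finishes the proof. ∎

### 4.2 Disks in leaves have least weight

Split $B(u)$ along finitely many blocks. A surface transverse to the resulting branched surface can be made vertical in its fibered neighborhood without changing weight. It then meets the leaves in *level curves*.

**Lemma 4.2.** *Suppose $u$ is lw-taut. Let $D\subset N$ be an embedded disk whose boundary lies in a leaf and which is transverse to that leaf along $\partial D$. Then $\partial D$ bounds a disk in its leaf of weight at most $w(D)$.*

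*Proof.* Put $D$ in the position just described and lift it to the universal cover. The lift meets finitely many of the blocks. Cutting at their heights divides $D$ into finitely many parts of two kinds:

- planar surfaces properly embedded in plateaus;
- annuli of weight zero, filled by level curves $c_s$, $a<s<b$, that all follow one closed path in the branched surface.

We prove the assertion for the boundary curves of these parts, working outward from the innermost ones.

Let $P$ be a planar part, with outer boundary $c_0$ and inner boundaries $c_1,\dots,c_k$. Suppose that each inner $c_i$ bounds a disk $D_i$ in its leaf. We need a disk for $c_0$ of weight at most $w(P)+\sum w(D_i)$. If $c_0$ lies in some $D_i$, we have one. Otherwise, cap $P$ with the $D_i$ pushed into the plateau, nested disks at different depths. This is a properly embedded disk in a block, and $(*)$ applies.

Now consider an annular part, and fix $m$. Its curves have parallel copies $c_s^\pm\subset\Sigma_s^\pm$. Let $J^\pm$ be the set of $s$ for which $c_s^\pm$ bounds a disk of weight at most $m$ in its leaf. Here $J^+\subset[a,b)$ and $J^-\subset(a,b]$.

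The lifted branched surface carries only finitely many disks with the given boundary and weight at most $m$. Each of them lies in $\Sigma_s^+$ for $s$ in some interval $[p,q)$, and in $\Sigma_s^-$ for $s\in(p,q]$. Applying the planar case to the vertical annulus between $c_s^-$ and $c_s^+$ shows that $J^+$ and $J^-$ agree on $(a,b)$. So their common part is open and closed in $(a,b)$, and $a\in J^+$ if and only if $b\in J^-$. The assertion therefore passes across the annulus. ∎

### 4.3 A block with an lw-taut level system is lw-taut

**Proposition 4.3.** *Suppose that $N$ is irreducible, that $R_\pm(N)$ have no sphere components, and that $N$ has an lw-taut level system. Then $N$ is lw-taut.*

*Proof.* Open finitely many small product blocks so that no fiber of the neighborhood of the branched surface runs from $R_-(N)$ to $R_+(N)$. Collapsing the fibers then tiles $N$ by lw-taut blocks $N_i$.

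Let $S$ be a spanning surface of least cost and, subject to that, with fewest components. It is incompressible. Make $\partial S$ transverse to the vertical arcs of the sutures, and make $S$ transverse to the tiling.

We first arrange that no level curve bounds a disk in $S$. Disks bounded by level curves are nested or disjoint, and each contains a component of some $S\cap N_i$. So each lies in one of finitely many maximal such disks. The boundary of a maximal disk lies in the boundary of a plateau, and outside the disk $S$ continues into that plateau.

Replace each maximal disk by the disk in a leaf given by Lemma 4.2, pushed into that plateau. The result $S'$ is embedded. Indeed, a disk in a leaf meets $S$ in level curves, which are trivial in $S$ by incompressibility and so lie in the maximal disks. Nested disks can be pushed to different depths.

We have $c(S')\le c(S)$, and $S'$ is homologous to $S$ relative to its boundary, by irreducibility. So there is an integer-valued function on $N\setminus S'$ that jumps by one across $S'$, equals $0$ near $R_-$, and equals $1$ near $R_+$. The part of $S'$ between the values $0$ and $1$ is a spanning surface. By the choice of $S$, it is all of $S'$. We may therefore replace $S$ by $S'$, enlarging the tiles to contain the new disks. No trivial level curves remain.

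Let $W$ be the lower part cut off by $S$. In $N_i$, form the surface
$$S_i=(S\cap N_i)\cup(R_+(N_i)\cap W)\cup(R_-(N_i)\setminus W).$$
A sphere component of $S_i$ would contain a null-homotopic closed level curve of $S$, or else be a component of $S$ or of $R_\pm(N_i)$. None of these exists, so $S_i$ is a spanning surface of $N_i$. We claim that
$$c(S)-c(R_-(N))=\sum_i\bigl(c(S_i)-c(R_-(N_i))\bigr).$$
For $w$, each point of $\Gamma$ on an interior wall of the tiling is counted once in $\sum w(S_i)$ and once in $\sum w(R_-(N_i))$. For $e$, delete $\beta$ and use $\chi(S)-\chi(R_-)=2\chi(W,R_-)$. The right side of this identity is additive, because the sets $W\cap(N_i\setminus R_-(N_i))$ partition $W\setminus R_-(N)$.

Every term of the sum is nonnegative, so $c(S)\ge c(R_-(N))$. The same argument applies to $R_+(N)$. ∎

## 5 Lw-taut level systems form a compact family

Call $N$ *admissible* if it is $Y$, or a connected cellular block of an lw-taut level system on $Y$.

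### 5.1 Every closed surface carried meets $\beta$

**Lemma 5.1.** *Let $B\subset Y$ be the branched surface of an lw-taut level system, or be obtained from one by inserting lw-taut level systems.*

1. *Every nonempty closed surface carried by $B$ meets $\beta$.*
2. *$B$ carries only finitely many compact surfaces that miss $\beta$ and are bounded by distinct sutures.*
3. *Any complementary region can be reached from any other by crossing disks of $B$ in the positive direction.*

*Proof.* Let $F$ be a closed surface carried by $B$ that misses $\beta$. It is null-homologous, so its sector weights are the jumps of an integer-valued function $f$ on the complementary regions $C$. Then
$$w(F)=\sum_C f(C)\bigl(w(R_-(C))-w(R_+(C))\bigr)=0.$$
As $F$ is normal, it is empty. This proves (1).

If (2) fails, infinitely many such surfaces have the same boundary. By Dickson's lemma, the weight vector of one dominates that of another. The difference defines a closed surface missing $\beta$, contrary to (1).

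If (3) fails, the regions reachable from some region form a proper subset. The jumps of its indicator function are nonnegative, and they define a null-homologous closed surface carried by $B$. This again contradicts (1). ∎

In particular, (1) and (2) hold for the branched surface of an lw-taut level system on an admissible $N$. By (2), such a branched surface has only finitely many possible short windows, whatever the heights.

### 5.2 Only finitely many branched surfaces occur

**Lemma 5.2.** *Let $N$ be admissible. The lw-taut level systems on $N$, for all actions, have only finitely many branched surfaces.*

*Proof.* It suffices to bound the number of folds on edges. Below, "bounded" means bounded in terms of $N$ alone.

Take the union of the three-dimensional folds and of those folds on faces and edges that are adjacent only to three-dimensional folds. After shrinking, this is an $I$-bundle missing $\beta$, whose vertical boundary misses $\Gamma$. Every fold outside it lies on the boundary of an exceptional three-dimensional piece, so there are boundedly many of those. Consequently the base of the bundle has boundedly many boundary curves, and they cross boundedly many faces.

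Let $E$ be a component of the base. Let $\widehat E$ be the horizontal boundary over $E$, which lies in $R_-$, say. We show that $w(\widehat E)$ is bounded, and that $E$ is not closed. This will prove the lemma.

The curves of $\partial\widehat E$ belong to a finite set of isotopy classes in $N\setminus\Gamma$. If such a curve bounds a disk in its leaf, it therefore bounds an embedded disk of bounded weight in $N$. Both disks induce the Seifert framing, so the second can be made transverse to the leaf along its boundary. By Lemma 4.2, the disk in the leaf has bounded weight. If one of these disks contains a component of $\widehat E$, we are done.

Suppose that none does. If one end of a vertical boundary annulus bounds a disk in a leaf, then so does the other, by $(*)$. The two disks and the annulus form a sphere. Let $p$ be the number of annuli of this kind.

In a block containing all these disks, modify $R_-$ by replacing $\widehat E$ with the vertical boundary and discarding the $p$ spheres. The result $S$ is a spanning surface, with
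$$e(S)=e(R_-)+2(\chi(E)+p),\qquad w(S)\le w(R_-)-w(\widehat E).$$
If $\chi(E)+p>0$, then $E$ with its $p$ circles capped is a disk, a sphere or a projective plane. In that case a component of $\widehat E$ lies in a disk of the excluded kind, or in a sphere leaf. So $\chi(E)+p\le0$, and lw-tautness forces $w(\widehat E)=0$. In particular $E$ is not closed. ∎

### 5.3 Limits are lw-taut

**Proposition 5.3.** *Let $N$ be admissible. Let $u_n$ be lw-taut level systems on $N$, possibly for different actions, with a common branched surface $B$. Suppose that the height of each lifted core converges, and that the limits are equivariant for some action. Then the limits define an lw-taut level system $u$ for that action.*

*Proof.* In each tree, collapse the edges whose ends have the same limiting height. This defines $u$, and its leaves are carried by $B$.

By Lemma 4.1 it suffices to treat a large connected cellular block $N'$ in a plateau of $u$. We take $N'$ to contain all pieces of that plateau onto which cores of $B$ collapse.

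By Lemma 5.1(1), no leaf of $u$ is closed and disjoint from $\beta$. So $R_\pm(N')$ have no sphere components. Also, $N'$ is irreducible. Otherwise a ball in $N$ bounded by a sphere in $N'$ would contain a whole component of the split branched surface. That component lifts to the universal cover, and so it contains a closed leaf.

We now restrict $u_n$ to $N'$. A lifted three-dimensional piece of $N'$ corresponds to a point $x$ of a tree for $u$. Take the subtree for $u_n$ that collapses to $x$, with its heights, and prolong each edge leaving it to a monotone ray. If $x$ is interior to an edge that is not collapsed, the result is a line. These trees agree on faces, and define a level system $u_n'$ on $N'$. Its cores are the cores of $B$ that collapse into $N'$.

The branched surface of $u_n'$ does not depend on $n$, and every surface it carries is carried by $B$. So it satisfies Lemma 5.1(1), and hence (2). Let $E$ be one of its finitely many possible short windows, and lift the finitely many disks of $E$, starting from an adjacent core. The height of that core converges to the height of the lifted $N'$. The far ends of the prolonged edges converge to other heights. Hence, for large $n$, if $E$ is a window of $u_n'$, its disks lie on the original edges and not on their prolongations. It is then a window of $u_n$.

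Thus for large $n$ the capped cores of $u_n'$ are blocks of $u_n$. By Lemma 4.1, $u_n'$ is lw-taut. By Proposition 4.3, so is $N'$. ∎

## 6 Lw-taut level systems can be lowered

### 6.1 Actions by translations have lw-taut level systems

**Lemma 6.1.** *Let $N$ be an admissible block that does not contain all of $\beta$, and let $\psi:\pi_1N\to\mathbb R$ be a nonzero homomorphism. Alternatively, let $N=Y$ and $\psi=\phi$. Then $N$ has an lw-taut level system for the action $h\cdot x=x+\psi(h)$, whose cores have heights in the closure of the image of $\psi$.*

*Proof.* Suppose first that $\psi$ has image $\mathbb Z$. We construct a surface $F$ of least cost dual to $\psi$. If $N=Y$, take a closed surface of least cost, without spheres, in that class.

Otherwise, choose an incompressible surface $S_0$ dual to $\psi$, without spheres and disjoint from $\beta$. Choose it to meet the sutures in vertical arcs, and so that no component of $\partial S_0$ bounds a disk in $R_\pm$. Let $F_0$ be its oriented sum with infinitely many parallel copies of $R_+$ and $R_-$, accumulating on $R_\pm$. Let $N_k\cong N$ be the complement of collars of $R_\pm$ that contains the first $k$ copies of each.

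A *front* is a surface $F$ without spheres which, for some $k$, agrees with $F_0$ outside $N_k$ and along the sutures, and is homologous to $F_0$ in $N_k$ relative to its boundary. Its relative cost $c(F)-c(F_0)\in\mathbb Z^2$ is well defined. We claim that the relative cost has a minimum.

Let $S$ be an incompressible surface without spheres, homologous to $F_0\cap N_k$ relative to its boundary. We remove trivial circles of $S\cap S_0$ by disk exchanges, always using the lightest innermost disk, so that neither weight increases. Now form the oriented sum of $S$ and $-S_0$, joining their common boundary in $R_\pm(N_k)$. Every sphere in this sum uses part of that common boundary, so the number of spheres is bounded. The sum represents $2k[R_+]$, and therefore contains disjoint spanning surfaces $Z_1,\dots,Z_{2k}$. They satisfy
$$\sum_j e(Z_j)\le e(S)+C,\qquad \sum_j w(Z_j)\le w(S)+C,$$
with $C$ independent of $S$ and $k$.

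Each $c(Z_j)\ge c(R_+)$, while $c(F_0\cap N_k)=2k\,c(R_+)+O(1)$. Compression does not increase $e$, so the first inequality bounds the relative $e$ of all fronts from below. Let $F$ attain the least value. After compressible tori are discarded, $F\cap N_k$ is incompressible. Taking it as $S$, we find that all but boundedly many $Z_j$ have $e(Z_j)=e(R_+)$, and hence $w(Z_j)\ge w(R_+)$. The second inequality now bounds the relative weight from below. This proves the claim.

Let $F$ have least cost. The usual normalizing moves do not increase the cost, and $F$ is already normal near $R_\pm$. So we may take $F$ normal. Give the complementary regions of its preimage the integer heights determined by $\psi$, and let $u$ increase by one across each sheet. This is a level system.

Its plateaus at non-integer heights are products. Those at integer heights are the complementary regions of $F$. They are irreducible, because components of $F$ inside a ball could be discarded. Given a spanning surface of a block in such a region, substitute it for $R_+$ or $R_-$ of that block in $F$. As in Lemma 4.1, no sphere is created. The cost cannot decrease, so the block is lw-taut. After rescaling, this proves the lemma whenever $\psi$ has cyclic image.

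Now suppose that $\psi$ has dense image. Fix one of the finitely many branched surfaces of Lemma 5.2. The pairs consisting of a class in $H^1(N;\mathbb R)$ and equivariant heights for the cores form a finite-dimensional vector space. By Lemmas 4.1 and 5.1(2), lw-tautness depends only on which of finitely many surfaces are windows. Following a window disk by disk, we see that this is decided by finitely many comparisons of heights.

The lw-taut pairs therefore form a finite union of relatively open polyhedral cones. The closures of these cones, for all the branched surfaces, project to a closed subset of $H^1(N;\mathbb R)$. This subset contains every nonzero rational class, so it contains $\psi$. Proposition 5.3 completes the proof. ∎

### 6.2 Insertion preserves lw-tautness

**Lemma 6.2.** *Let $u$ be an lw-taut level system on $Y$. On each capped core $N_i$, choose an lw-taut level system $u_i$ for an action of the image of $\pi_1N_i$ in $G$. Let $B^+$ be obtained by inserting the $u_i$. Let $u^{(n)}$ be level systems on $Y$ with branched surface $B^+$, and suppose that for each pair of lifted cores of $B^+$ the following hold for all large $n$:*

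- *if their $u$-heights differ, then $u^{(n)}$ orders them as $u$ does;*
- *if they lie in the same lift of $N_i$, then $u^{(n)}$ compares them as $u_i$ does.*

*Then $u^{(n)}$ is lw-taut for large $n$.*

*Proof.* By Lemma 5.1, $B^+$ has finitely many possible short windows, and each is attached to a core. Let $E$ be one that is a window for infinitely many $n$. Lift it, attached to a lifted core $C$.

Each disk of the lift belongs to a tree edge running from some core $C_-$ up to some core $C_+$. For infinitely many $n$ we have $u^{(n)}(C_-)<u^{(n)}(C)<u^{(n)}(C_+)$. Hence $u(C_-)\le u(C)\le u(C_+)$. So $E$ lies in the plateau of $u$ that contains $C$.

Suppose that $E$ enters the product over a long window $E'$ of $u$. There it is transverse to the vertical fibers, so part of $E$ is a finite cover of $E'$. This is impossible, since $E'$ is noncompact or meets $\beta$. Therefore $E$ lies in one $N_i$. By the second hypothesis it is a window of $u_i$.

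For large $n$, the capped cores of $u^{(n)}$ are thus blocks of the $u_i$, and Lemma 4.1 applies. ∎

### 6.3 The knot $\beta$ can be moved into a core

**Definition 6.3.** An action of $G$ on $\mathbb R$ is *tame* if, whenever a finitely generated subgroup $H$ fixes a point $t$, one of the following holds.

1. $H$ fixes a sequence of points $t_n<t$ converging to $t$.
2. There are a nonzero homomorphism $\psi:H\to\mathbb R$ and a strictly increasing map $\iota:\overline{\psi(H)}\to(-\infty,t)$ such that $h\,\iota(r)=\iota(r+\psi(h))$ and $\iota(r)\to t$ as $r\to\infty$.

**Theorem 6.4.** *Suppose that a tame action of $G$ has an lw-taut level system $u_0$, and that $\mu$ has a fixed point in $(-\infty,u_0(v)]$. Then the action has an lw-taut level system in which $\beta$ lies in a core.*

*Proof.* Let $\mathcal S$ be the set of values $u(v)$, as $u$ ranges over the lw-taut level systems for this action.

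We first show that $\mathcal S$ is closed. Suppose that $u_n(v)$ converges. By Lemma 5.2 we may assume that the $u_n$ have a common branched surface. By Lemma 5.1(3), for each lifted core $C$ there are $a,b\in G$, independent of $n$, with
$$a\,u_n(v)\le u_n(C)\le b\,u_n(v).$$
So all heights converge along a subsequence, and Proposition 5.3 applies.

Next let $t=u(v)\in\mathcal S$, with $\mu t\ne t$. We show that $t$ is a limit of smaller points of $\mathcal S$. Let $N_1$ be the capped core containing $v$, and let $H$ be the stabilizer of its lift through $v$. Then $H$ is finitely generated and fixes $t$. In particular, $N_1$ does not contain all of $\beta$.

In case (1) of Definition 6.3, give $N_1$ the constant level system and move its chosen lift to height $t_n$. In case (2), give $N_1$ the level system $u_1$ of Lemma 6.1 for $\psi$. Choose $r_n\to\infty$ in $\psi(H)$, and give each core $C$ in the chosen lift the height $\iota(u_1(C)+r_n)$. In both cases, extend equivariantly, and give the other capped cores their constant level systems at their present heights.

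The new heights converge to the old ones. For large $n$ they increase across every disk, and they satisfy the hypotheses of Lemma 6.2. We obtain lw-taut level systems whose values at $v$ are smaller than $t$ and converge to $t$.

Let $s$ be the largest fixed point of $\mu$ with $s\le u_0(v)$. By the two facts just proved, the minimum of $\mathcal S\cap[s,\infty)$ exists and equals $s$. Take $u$ with $u(v)=s$. Then $u(\mu v)=u(v)$. Since $u$ is nondecreasing along the lift of $\beta$, it is constant there. ∎

## 7 Knots with a nonnegative root are persistently foliar

**Theorem 7.1.** *Suppose that $P_\kappa$ has a root in $[0,\infty)$.*

1. *If $\kappa$ has no companion of nonzero winding number, and in particular if $\kappa$ is hyperbolic, then $\kappa$ is persistently foliar.*
2. *For every $\alpha\in\mathbb Q$, the $\alpha$-surgery on $\kappa$ contains a co-oriented taut foliation, unless $\kappa$ is a cable and $\alpha$ is its cabling slope.*

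**Corollary 7.2.** *A hyperbolic knot is persistently foliar if its Alexander polynomial is trivial, if the leading coefficient of its Conway polynomial is negative, or if its group is bi-orderable. So is every composite knot with such a summand.*

*Proof.* In the first case $P_\kappa(0)=0$. In the second, the Conway-normalized $\Delta_\kappa$ is positive at $1$ and negative for large $t$. In the third, Ito [It] shows that $\Delta_\kappa$ has a positive real root if its breadth is $2g$. The statement about composite knots follows from [DR1, Proposition 4.1]. ∎

**Corollary 7.3.** *If $P_\kappa$ has a root in $[0,\infty)$, then $\kappa$ satisfies the cabling conjecture, and a nontrivial surgery on $\kappa$ contains a co-oriented taut foliation if and only if it is irreducible.*

*Proof.* Cabling surgeries are reducible. A manifold with a co-oriented taut foliation is irreducible or is $S^1\times S^2$, and the latter is not a surgery on a nontrivial knot [G3]. ∎

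We prove Theorem 7.1 in four steps. Sections 7.1 and 7.2 construct a tame action from a positive root and from the root $0$, respectively. Section 7.3 finds an lw-taut level system for it, and Section 7.4 builds the foliations. Throughout, $K=\ker\phi$.

### 7.1 A positive root gives a tame action

Suppose that $\Delta_\kappa$ has a positive root. Since $\Delta_\kappa$ is symmetric and $\Delta_\kappa(1)=\pm1$, it has a root $\zeta>1$. The Alexander module is $H_1(K)$. So there is a nonzero homomorphism $y:K\to\mathbb R$ with $y(\mu k\mu^{-1})=\zeta y(k)$. Let $G$ act by
$$k\mu^n\cdot x=\zeta^nx+y(k).$$
Then $\mu$ fixes $0$, and $G$ fixes no point.

An element $h$ fixing $t$ acts by $x\mapsto t+\zeta^{\phi(h)}(x-t)$. So a subgroup $H$ fixing $t$ either acts trivially, or satisfies Definition 6.3(2) with $\psi=-\phi|_H$ and $\iota(r)=t-\zeta^{-r}$. The action is tame.

### 7.2 The root $0$ gives a tame action

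Suppose that $\det V=0$. Cap off the Seifert surface to a closed surface $R\subset Y$, and let $M$ be $Y$ cut along $R$. By [G3], $Y$ is irreducible in the usual sense, and $R$ is $\pi_1$-injective and norm-minimizing. In this subsection $\beta$ plays no role. Both maps $H_1(R;\mathbb Q)\to H_1(M;\mathbb Q)$ have rank less than $2g$.

A lift of $R$ cuts the infinite cyclic cover of $Y$ in two. Let $A\le K$ be the fundamental group of the half for which $A\le\mu A\mu^{-1}$. Then $\mu A\mu^{-1}=A*_{\pi_1R}\pi_1M$, and $K=\bigcup_n\mu^nA\mu^{-n}$.

**Lemma 7.4.** *Let $Q\le K$ contain $\mu A\mu^{-1}$ and be finitely generated over $A$. Then some nonzero homomorphism $Q\to\mathbb Z$ vanishes on $A$.*

*Proof.* The chosen half lifts to the cover of $Y$ with group $Q$. Let $W$ be the closure of its complement. Then $Q=A*_{\pi_1R}\pi_1W$, and normal forms show that $\pi_1W$ is finitely generated. Let $W_0$ be a compact core of $W$ that contains $R$ and has no sphere boundary components [Mc].

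The surface $\partial W_0\setminus R$ maps to a singular surface in $Y$ homologous to $R$. The singular and embedded Thurston norms agree [G1, Corollary 6.18], so this surface has total genus at least $g$. Thus $\partial W_0$ has total genus at least $2g$, and $b_1(W)\ge2g$.

On the other hand, $H_1(R;\mathbb Q)\to H_1(W;\mathbb Q)$ factors through $H_1(M;\mathbb Q)$, so it is not onto. Choose a nonzero class in $H^1(W;\mathbb Z)$ that vanishes on $R$, and extend it by zero on $A$. ∎

Call a subgroup $Q$ with $A\le Q\le K$ *rigid* if it is finitely generated over $A$ and every homomorphism $Q\to\mathbb Z$ vanishing on $A$ is zero. Two rigid subgroups generate a rigid subgroup, so the union $C$ of all of them is a subgroup. Set $C_n=\mu^nC\mu^{-n}$.

If $Q$ is rigid, then $\langle Q,\mu A\mu^{-1}\rangle$ has the same property relative to $\mu A\mu^{-1}$. So $C\le C_1$. By Lemma 7.4, $\mu A\mu^{-1}$ is not contained in $C$. Hence the $C_n$ increase strictly, and their union is $K$.

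If $S\subset K$ is finite and not contained in $C$, then some nonzero homomorphism $\langle C,S\rangle\to\mathbb Z$ vanishes on $C$. Otherwise a positive power of each element of $S$ would be a product of commutators and elements of $C$. These expressions involve finitely many elements of $C$, all lying in one rigid subgroup $Q_0$. Then $\langle Q_0,S\rangle$ would be rigid, giving $S\subset C$.

**Lemma 7.5.** *There is a $C_1$-invariant total order on $C_1/C$ with the following property. For each finitely generated $H\le C_1$ not contained in $C$, there is a nonzero homomorphism $\psi:H\to\mathbb R$ such that $\psi(h)>0$ implies $hC>C$.*

*Proof.* Let $S_1\subset C_1$ be finite. As long as $S_i\not\subset C$, choose a nonzero $\psi_i:\langle C,S_i\rangle\to\mathbb Z$ vanishing on $C$, and put $S_{i+1}=S_i\cap\ker\psi_i$. This process stops. Give each element of $S_1\setminus C$ the sign of the first $\psi_i$ that does not vanish on it.

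Take a limit along an ultrafilter as $S_1$ exhausts $C_1$. Every element outside $C$ receives a sign, and inversion reverses it. The positive elements are closed under products, and under multiplication by $C$ on either side. This defines the order.

Given $H$, let $S_1$ contain a fixed finite generating set. Take the first $\psi_i$ that is nonzero on $H$, and rescale its restriction to have norm one in $\operatorname{Hom}(H,\mathbb R)$. The limit of these restrictions is the required $\psi$. ∎

Transport this order to each $C_{n+1}/C_n$ by conjugation by $\mu^n$. Together these orders define a lexicographic order on $\Omega=K/\bigcap_nC_n$. It is invariant under $G$, where $K$ acts by multiplication and $\mu$ by conjugation. The conclusion of Lemma 7.5 holds at every $x\in\Omega$, for each finitely generated subgroup of $K$ that moves $x$.

Take the dynamical realization [Na]. Thus $\Omega$ is embedded in $\mathbb R$, unbounded in both directions, and $G$ acts on $\mathbb R$, affinely on the gaps of $\overline\Omega$. The element $\mu$ fixes the trivial coset, and $G$ fixes no point.

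Call the closed convex hull of the image of a coset $kC_n$ an *interval of level $n$*. Intervals of the same level have disjoint interiors. Each lies in the interior of an interval of the next level. An element $a\in G$ permutes these intervals and raises levels by $\phi(a)$. The intervals $I_n$ belonging to the subgroups $C_n$ exhaust $\mathbb R$.

**Lemma 7.6.** *This action is tame.*

*Proof.* Let $H$ be finitely generated and fix $t$. Suppose that Definition 6.3(1) fails, so that $t$ is the right endpoint of a component $J$ of $\mathbb R\setminus\operatorname{Fix}(H)$.

Suppose first that $H\le K$. A subgroup preserving a gap fixes it pointwise, so $J$ contains a point $x\in\Omega$. Take $\psi$ from Lemma 7.5 at $x$. Then $\psi(h)<\psi(h')$ implies $hx<h'x$. Define
$$\iota(r)=\sup\{hx:\psi(h)\le r\}.$$
This map is nondecreasing and equivariant, takes values in $J$, and tends to $\sup Hx=t$. Suppose that $\iota(r)=\iota(r')$ for some $r<r'$ in $\overline{\psi(H)}$. An element $h$ with $0<\psi(h)\le r'-r$ then fixes $\iota(r)$, which contradicts $\iota(r+n\psi(h))\to t$. So $\iota$ is strictly increasing.

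Now suppose that $\phi(H)\ne0$. The point $t$ is interior to an interval $J_n$ of level $n$ for all large $n$. Applying elements of $H$ shows that this holds for all $n$, and that $hJ_n=J_{n+\phi(h)}$. The intersection of the $J_n$ contains at most one point of $\Omega$, so $H$ fixes it pointwise. Its left endpoint must therefore be $t$. Take $\psi=-\phi|_H$, and let $\iota(r)$ be the left endpoint of $J_{-r}$. ∎

### 7.3 Both actions have lw-taut level systems

By Lemma 6.1, $Y$ has an lw-taut level system $u$ for the translation action $\phi$, whose cores have integer heights. For each capped core $N_i$, choose a lift at height $0$. Its stabilizer $H_i$ is a finitely generated subgroup of $K$. In particular, $N_i$ does not contain all of $\beta$.

For the action of Section 7.1, $H_i$ acts by the translations $y$. Let $u_i$ be the level system given by Lemma 6.1 for $y|_{H_i}$, or the constant one if $y|_{H_i}=0$. Give the cores in the chosen lift the heights $u_i+n$, and extend equivariantly. The translate of such a core by $a\in G$ has height $\zeta^{\phi(a)}n+O(1)$ as $n\to\infty$.

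For the action of Section 7.2, let $x_n$ be the right endpoint of $I_n$. For each $a\in G$ we have $ax_n=x_{n+\phi(a)}$ once $n$ is large. In particular, each $H_i$ fixes $x_n$ for large $n$. Let the $u_i$ be constant, give the chosen lifts the height $x_n$, and extend equivariantly.

In both cases the heights increase across every disk for large $n$, and the hypotheses of Lemma 6.2 hold. So the action has lw-taut level systems with arbitrarily large value at $v$. Theorem 6.4 now gives the following.

**Proposition 7.7.** *If $P_\kappa$ has a root in $[0,\infty)$, then some action of $G$ on $\mathbb R$ without a global fixed point has an lw-taut level system in which $\beta$ lies in a core.* ∎

### 7.4 The leaves extend to taut foliations

*Proof of Theorem 7.1.* Take the level system of Proposition 7.7. No leaf meets $\beta$. So every long window is noncompact, and by Lemma 5.1(1) no leaf is closed.

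Delete a small neighborhood of $\beta$, and open the finitely many plateaus that contain cores. We obtain a co-oriented lamination $\mathcal L$ of $X$, disjoint from $\partial X$ and without compact leaves. Its complement consists of the capped cores and of products over noncompact windows.

Let $N_0$ be the capped core containing $\partial X$, which we regard as a torus suture. Since $G$ fixes no point, $N_0\ne X$. As there are no closed leaves, every capped core has $R_+$ and $R_-$ nonempty.

Each capped core is taut in Gabai's sense. It is irreducible, with $R_\pm$ incompressible. Given a norm-minimizing surface in the class of $R_+$, cap its excess boundary circles in $\gamma$ in pairs. The result contains a spanning surface of no greater norm. Unless the capped core is a product ball, neither surface has disk components, and so the norm equals $e$.

Suppose that each capped core has been given an adapted foliation. The boundary circles of a noncompact window form part of a free basis of its fundamental group. So the suspensions on the sutures extend over the product on that window, transversely to the vertical fibers. Together with $\mathcal L$, this gives a co-oriented foliation. It has no compact leaves, and so is taut. The same construction works after Dehn filling $\partial X$.

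By Theorem 3.4, it remains only to foliate the piece $H\subset N_0$ lying between $\partial X$ and a sutured torus $T'$, or to foliate a filling of $H$. Let $\delta$ be the slope of the sutures on $T'$.

The image of $\pi_1H$ in $G$ fixes a point of $\mathbb R$, namely the height of a lift of $N_0$. If the closure of $X\setminus H$ were a solid torus, this image would be all of $G$. So $T'$ bounds a nontrivial knot exterior on one side, and a solid torus $U\subset S^3$ containing $\kappa$ on the other. The winding number of $\kappa$ in $U$ is nonzero, because $H$ is a rational homology cobordism. Thus either $H\cong T^2\times I$, or $T'$ is a companion torus of nonzero winding number.

Suppose that $H\cong T^2\times I$. Let $\alpha\ne\delta$ be any slope, rational or not. Start with the product of $I$ and the linear foliation of slope $\alpha$. Spin it along the direction $\delta$ onto the annuli $R_\pm\subset T'$. This is the stacked chairs construction used in [G2, DR1], and it gives an adapted foliation of $H$. So every slope other than $\delta$ is strongly realized by a co-oriented taut foliation of $X$. Since $S^3$ has no taut foliation, $\delta$ is the meridian, and $\kappa$ is persistently foliar. This proves (1), and it proves (2) in this case.

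Finally, suppose that $T'$ is a companion torus. If $\delta$ were not the meridian of $U$, then $U$ would be a taut sutured manifold, and we would obtain a taut foliation of $S^3$. So $\delta$ is the meridian of $U$. It is therefore homologous in $H$ to a nonzero multiple of the meridian of $\kappa$. For $\alpha\in\mathbb Q$, it follows that $\delta$ has infinite order in the first homology of the filling $H(\alpha)$.

If $H(\alpha)$ is irreducible, then the annuli $R_\pm$ are incompressible and $H(\alpha)$ is taut. Also $H_2(H(\alpha))=0$. So Theorem 3.4(1) gives it an adapted foliation, and the $\alpha$-surgery on $\kappa$ contains a co-oriented taut foliation.

If $H(\alpha)$ is reducible, we apply Scharlemann's theorem [Sc2]: a knot in a solid torus, not contained in a ball, has a reducible surgery only if it is a cable and the slope is that of the cabling annulus. This proves (2). ∎
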